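\documentclass[a4paper,11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[all]{xy}
\usepackage[margin=1.15in]{geometry}
\usepackage[colorlinks]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\renewcommand{\labelenumi}{(\roman{enumi})}

\newcommand{\cO}{\mathcal O}
\newcommand{\cI}{\mathcal I}
\newcommand{\cC}{\mathcal C}
\newcommand{\cD}{\mathcal D}
\newcommand{\cL}{\mathcal L}
\newcommand{\cN}{\mathcal N}
\newcommand{\cP}{\mathcal P}
\newcommand{\cQ}{\mathcal Q}
\newcommand{\cS}{\mathcal S}
\newcommand{\cT}{\mathcal T}
\newcommand{\fb}{\mathfrak b}
\newcommand{\fc}{\mathfrak c}
\newcommand{\bZ}{\mathbb Z}
\newcommand{\bQ}{\mathbb Q}
\newcommand{\bF}{\mathbb F}
\newcommand{\bE}{\mathbb E}
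\newcommand{\one}{\mathbf 1}
\newcommand{\id}{\mathrm{id}}
\newcommand{\pr}{\mathrm{pr}}
\newcommand{\HH}{H\!H}
\newcommand{\HC}{H\!C}
\newcommand{\quo}{/\!\!/}
\newcommand{\To}{\longrightarrow}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Tor}{Tor}
\DeclareMathOperator{\fib}{fib}
\DeclareMathOperator{\cone}{cone}

\begin{document}
\title{An Artin--Rees theorem for pro cdh-descent in $K$-theory}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove that the failure of $K$-theory to satisfy descent for an abstract blow-up square disappears, in degree $n$, after $O(n)$ further infinitesimal thickenings. This holds for all Noetherian algebraic stacks with affine stabilisers and finite cohomological dimension. Linear growth is optimal, already for affine schemes, and pro cdh-descent can fail for stacks of infinite cohomological dimension. We also prove pro cdh-descent for spectral schemes.
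\end{abstract}

\tableofcontents

\setcounter{section}{-1}
\section{Introduction}

The purpose of this paper is to determine how many infinitesimal thickenings are needed in the pro cdh-descent theorem for algebraic $K$-theory, and to extend that theorem to algebraic stacks with non-abelian reductive or unipotent stabilisers in characteristic zero, and to spectral schemes.

Consider a cartesian square of Noetherian algebraic stacks
\[\xymatrix{Y'\ar[r]\ar[d]&X'\ar[d]^f\\ Y\ar[r]&X.}\]
It is an \emph{abstract blow-up square} if $Y\to X$ is a closed embedding and $f$ is proper and an isomorphism over $U:=X\setminus Y$. We do not require $f$ to be representable. Let $\cI$ be the ideal of $Y$, and let $rY$ and $rY'$ be the substacks defined by $\cI^r$ and $\cI^r\cO_{X'}$. The obstruction to descent at level $r$ is the birelative spectrum
\[K(X,X',rY):=\fib\big(K(X,rY)\to K(X',rY')\big).\]

We call a Noetherian stack \emph{moderate} if its stabilisers are affine, and linearly reductive at points of positive characteristic. Equivalently, it has affine stabilisers and finite cohomological dimension \cite[Thm.~C]{HR15}. Every Noetherian scheme or algebraic space is moderate, and so is every Noetherian $\bQ$-stack with affine stabilisers.

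\begin{theorem}[Artin--Rees theorem for $K$-theory; see Thm.~\ref{thm:main}]\label{A}
For every abstract blow-up square of moderate stacks there is an integer $c$ such that the transition map
\[K_n(X,X',sY)\To K_n(X,X',rY)\]
is zero whenever $n\in\bZ$, $r\ge1$ and $s\ge r+c\max(n,1)$. In particular, $\{K_n(X,rY)\}_r\to\{K_n(X',rY')\}_r$ is an isomorphism of pro abelian groups for all $n\in\bZ$.
\end{theorem}

Here $K(X)$ is Efimov's $K$-theory \cite{Ef} of the quasi-coherent derived category $D(X)$. It is the usual non-connective $K$-theory of perfect complexes whenever $D(X)$ is compactly generated. This is the case for schemes, algebraic spaces, and moderate stacks with the resolution property \cite{HR17}. Thus the theorem applies to the equivariant $K$-theory of quasi-projective varieties with a linearised action of any linear algebraic group in characteristic zero.

Let us compare this with earlier work. The pro isomorphism was proved by Morrow \cite{Mo} for varieties, assuming resolution of singularities, and for finite-dimensional quasi-excellent $\bQ$-schemes. Kerz, Strunk and Tamme \cite{KST} proved it for all Noetherian schemes (see also \cite{LT19}), and Kelly, Saito and Tamme \cite{KeST} for quasi-compact, quasi-separated derived schemes. Bachmann, Khan, Ravi and Sosnilo \cite{BKRS} treated representable $f$ between stacks with affine diagonal and nice stabilisers, that is, extensions of finite groups of invertible order by groups of multiplicative type. This excludes, for instance, stabilisers $GL_2$ and $\mathbb G_a$. For truncating invariants, Levy and Sosnilo \cite{LS} have gone beyond nice stabilisers by extending trace methods to a large class of stacks. An approach to pro cdh-descent through condensed mathematics has been proposed by Clausen and Scholze; see the introduction of \cite{KeST}. To our knowledge the bound in Theorem \ref{A} is new even for varieties over $\bQ$.

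One would like $s$ to be independent of $n$, and one would like to allow all affine stabilisers. Both statements are false.

\begin{theorem}[Sharpness; see Section \ref{sec:sharp}]\label{B}
\leavevmode
\begin{enumerate}
\item Let $X=\Spec\bQ[t,x]/(tx^2)$, $X'=V(x^2)$ and $Y=V(t)$. Then the map $K_n(X,X',sY)\to K_n(X,X',rY)$ is non-zero whenever $1\le r\le s<n/2$.
\item For every prime $p$ there is an abstract blow-up square of Noetherian $\bF_p$-stacks with finite inertia, each a quotient of an affine scheme by $GL_{p^2}$, such that $\{K_0(X,X',rY)\}_r\ne0$ for the $K$-theory of perfect complexes.
\end{enumerate}
\end{theorem}

By (i), the order of growth in Theorem \ref{A} is optimal, and the pro cdh square need not be cartesian in the $\infty$-category of pro spectra; see Remark \ref{rem:BKRS}. In this example $U$ is singular, and that is unavoidable:

\begin{theorem}[Uniform descent; see Thm.~\ref{thm:smooth}]\label{C}
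For an abstract blow-up square of schemes of finite type over a field, with $X\setminus Y$ smooth, every localising invariant $E$ satisfies $\{E(X,X',rY)\}_r\simeq0$ in the $\infty$-category of pro spectra.
\end{theorem}

Our proofs do not use derived blow-ups. This lets us answer a question raised in the introduction of \cite{KeST}:

\begin{theorem}[Spectral schemes; see Thm.~\ref{thm:spectral}]\label{D}
$K$-theory satisfies pro cdh-descent, on homotopy groups, for proper, locally almost finitely presented morphisms of quasi-compact, quasi-separated spectral schemes.
\end{theorem}

We now outline the argument. Section \ref{sec:AR} shows that a category whose identity functor is killed by $\cI^a$ is recovered from its thickenings with a delay of $O(a)$ steps. Section \ref{sec:exc} proves an excision theorem for categories obtained by freely killing an endofunctor. In Section \ref{sec:desc} we use it to replace $D(X)\to D(X')$, in degrees below $m$, by a functor between categories killed by $\cI^{O(m)}$. The geometric inputs are Rydh's flatification theorem \cite{Ry} and Hall's theorem that smooth covers of moderate stacks are descendable \cite{Ha}.

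\subsection*{Notation, etc.}
Indexing is homological. Tensor products, pullbacks and pushforwards are derived, whereas products of ideals with sheaves are classical. Noetherian stacks are quasi-compact and quasi-separated. Spectral schemes have connective structure sheaves.

From Section \ref{ssec:exp} on, a \emph{category} is a presentable stable $\infty$-category, and functors between categories preserve colimits. A functor is \emph{strongly continuous} if its right adjoint preserves colimits. We use the following facts from \cite{Ef}. Dualisable categories include the compactly generated ones, and are closed under retracts, finite products, and passage to modules over a colimit-preserving monad. A localising invariant $E$ (always accessible and spectrum-valued) extends to dualisable categories and strongly continuous functors, and takes short exact sequences to fibre sequences.

\section{Artin--Rees properties of algebras and categories}\label{sec:AR}

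\subsection{Towers}
Let $g_r:A_r\to B_r$, for $r\ge1$, be a map of towers in an $\infty$-category. We call $g$ a \emph{$c$-isomorphism} if each transition morphism of arrows $g_{r+c}\to g_r$ factors through an arrow which is an equivalence. This means that the corresponding square has a diagonal filler $B_{r+c}\to A_r$. Such maps are isomorphisms of pro objects, and they are preserved by functors and retracts. In a stable $\infty$-category the maps $\fib g_{r+c}\to\fib g_r$ are then null.

\begin{lemma}\label{lem:towers}
\leavevmode
\begin{enumerate}
\item If two of $g$, $h$, $hg$ are a $c$-isomorphism and a $c'$-isomorphism, the third is a $(c+c')$-isomorphism.
\item A fibre product $g\times_hg'$ of $c$-isomorphisms $g,g'$ over a $c'$-isomorphism $h$ is a $(c+c')$-isomorphism.
\end{enumerate}
\end{lemma}
\begin{proof}
(i): If $g$ is a $c$-isomorphism, its fillers give morphisms $h_{r+c}\to(hg)_r$, whose composites with the natural morphisms $(hg)_r\to h_r$, in either order, are transition maps. So if one of $h$, $hg$ is a $c'$-isomorphism, the other is a $(c+c')$-isomorphism. Fillers for $h$ relate $g$ and $hg$ in the same way.

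(ii): Factor $g_{r+c+c'}\to g_{r+c'}$, $g'_{r+c+c'}\to g'_{r+c'}$ and $h_{r+c'}\to h_r$ through equivalences $e$, $e'$ and $e''$. The transition morphism of the fibre product factors through $e\times_{h_{r+c'}}e'$, and then through the equivalence $e\times_{e''}e'$.
\end{proof}

\subsection{Exponents}\label{ssec:exp}
Let $\cT$ be a presentably symmetric monoidal category. For a $\cT$-linear category $\cQ$ and an algebra $P$ in $\cT$, write $\cQ_P$ for the category of $P$-modules in $\cQ$. Fix a commutative algebra $A$ in $\cT$, put $N:=\fib(\one\to A)$, and define commutative algebras
\[A_0:=0,\qquad A_{j+1}:=A\times_{A\otimes A_j}A_j,\qquad S_j:=A_j\times_{A_j\otimes A_j}A_j.\]
Then $\fib(\one\to A_j)=N^{\otimes j}$ and $\fib(A_{j+1}\to A_j)=A\otimes N^{\otimes j}$.

An object $M$ of a $\cT$-linear category has \emph{exponent $\le a$} if $N^{\otimes a}\otimes M\to M$ is null, or equivalently if $M\to A_a\otimes M$ has a retraction. An $A$-module has exponent $\le1$. Exponents are subadditive in cofibre sequences, and do not increase under retracts or $\cT$-linear functors. The $\cT$-linear functors between two $\cT$-linear categories form a $\cT$-linear category, so they too have exponents. The \emph{exponent of $\cQ$} is that of $\id_\cQ$. The algebra $A$ is \emph{descendable}, in the sense of Mathew \cite{Ma}, if $\one$ has finite exponent.

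The next lemma turns a retraction of modules into a multiplicative one. It is in the spirit of Burklund's results on multiplicative structures on quotients \cite{Bu}.

\begin{lemma}\label{lem:telescope}
If $\cQ$ has exponent $\le a$, then $\cQ\to\cQ_{S_a}$ has a $\cT$-linear, strongly continuous retraction. In particular, if $\one$ has exponent $\le a$, there is a map of $\bE_1$-algebras $S_a\to\one$.
\end{lemma}
\begin{proof}
Put $B=A_a$, and let $\phi:B\otimes\id_\cQ\to\id_\cQ$ be a $\cT$-linear retraction of the unit $\eta$. Base change along the two projections $S_a\to B$ sends an $S_a$-module $M$ to $B$-modules $M_1$ and $M_2$, with an equivalence $M_1\otimes B\simeq B\otimes M_2$. We obtain natural maps
\[M_1\to M_1\otimes B\simeq B\otimes M_2\xrightarrow{\phi}M_2,\qquad M_2\to B\otimes M_2\simeq M_1\otimes B\xrightarrow{\phi}M_1.\]
Set $\rho(M):=\operatorname{colim}(M_1\to M_2\to M_1\to\cdots)$. This is a $\cT$-linear functor $\cQ_{S_a}\to\cQ$.

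If $M=S_a\otimes x$, then $M_1=M_2=B\otimes x$. By naturality of $\phi$ with respect to $\eta_x:x\to B\otimes x$, both displayed maps are $\eta_x\phi_x$. Since $\phi\eta\simeq\id$, we get $\rho(S_a\otimes-)\simeq\id$ as $\cT$-linear functors. The right adjoint of $\rho$ is therefore a section of the forgetful functor, which is conservative and preserves colimits. Hence $\rho$ is strongly continuous. For the last assertion take $\cQ=\cT$, and apply $\rho$ to the endomorphism algebra in $\cT$ of the free module $S_a$.
\end{proof}

\begin{corollary}\label{cor:nil}
Let $\{P_r\}_r$ be a tower of commutative algebras such that $A\to A\otimes P_r$ is a $c$-isomorphism of $\bE_1$-algebras. If $\cQ$ is dualisable and of exponent $\le a$, then $E(\cQ)\to E(\cQ_{P_r})$ is a $2ac$-isomorphism for every localising invariant $E$. If $A\to\{A\otimes P_r\}_r$ is only a pro isomorphism, then so is $E(\cQ)\to\{E(\cQ_{P_r})\}_r$.
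\end{corollary}
\begin{proof}
The map $B\to B\otimes P_r$ is a $c$-isomorphism for $B=A$, hence for $B=A\otimes A_j$. By Lemma \ref{lem:towers}(ii) and induction, it is a $jc$-isomorphism for $B=A_j$, hence also for $B=A_j\otimes A_j$. So it is a $2ac$-isomorphism for $B=S_a$. By Lemma \ref{lem:telescope}, $\cQ\to\cQ_{P_r}$ is a retract of $\cQ_{S_a}\to\cQ_{S_a\otimes P_r}$. The same argument applies to pro isomorphisms.
\end{proof}

\subsection{Moderate stacks}
Morphisms between moderate stacks are concentrated. Hence pushforward has finite cohomological dimension, preserves colimits, and satisfies the projection formula and derived base change \cite[\S2]{HR17}. We use the following theorem of Hall \cite[Prop.~6.11 \& Thm.~7.1]{Ha}: \emph{if $X$ is moderate and $\pi:V\to X$ is a smooth surjection from an affine scheme, then $\pi_*\cO_V$ is descendable in $D(X)$.} Since $\pi_*$ is conservative, the projection formula gives $D(V)=D(X)_{\pi_*\cO_V}$.

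\begin{lemma}
If $X$ is moderate then $D(X)$ is dualisable.
\end{lemma}
\begin{proof}
Put $\cT=D(X)$ and $A=\pi_*\cO_V$. Consider the class of commutative algebras $B$ for which $\cT_B$ is dualisable. It contains $A$, and it contains every algebra under one of its members.

It is also closed under fibre products. Indeed, if $B=B_1\times_{B_{12}}B_2$, then base change and fibre product exhibit $\cT_B$ as a retract of the category of diagrams of modules $M_1\to M_{12}\leftarrow M_2$. That category is monadic over $\cT_{B_1}\times\cT_{B_{12}}\times\cT_{B_2}$. So the class contains every $S_a$, and $\cT$ is a retract of some $\cT_{S_a}$ by Lemma \ref{lem:telescope}.
\end{proof}

\begin{proposition}\label{prop:AR}
Let $g:Z\to X$ be a morphism of moderate stacks, and $\cI\subseteq\cO_X$ the ideal of a closed substack $Y$. For some $c$, the maps
\[g^*(\cO_X/\cI^r)\To\cO_Z/\cI^r\cO_Z\qquad\text{and}\qquad\cO_Y\To\cO_Y\otimes\cO_X/\cI^r\]
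are $c$-isomorphisms of $\bE_1$-algebras in $D(Z)$ and $D(X)$ respectively.
\end{proposition}
\begin{proof}
For the second map, take $Z=Y$ in the first, apply Lemma \ref{lem:towers}(i) to its section, and push forward to $X$.

The first assertion is local. To see this, let $\pi:V\to Z$ be a smooth affine cover and put $A=\pi_*\cO_V$. By Lemma \ref{lem:telescope}, any map $h$ of towers of algebras is a retract of some $S_a\otimes h$. This is an iterated fibre product of maps obtained by tensoring $A\otimes h=\pi_*\pi^*h$ with fixed algebras. By Lemma \ref{lem:towers}(ii) we may therefore assume that $X=\Spec R$ and $Z=\Spec B$.

Let $\Lambda=\bZ[x_1,\dots,x_d]\to R$ send the $x_i$ to generators of $\cI$, and put $B_r:=B\otimes_\Lambda\Lambda/(x)^r$. Then
\[\pi_jB_r=\Tor_j^{B[x]}(B,B[x]/(x)^r),\]
which vanishes for $j>d$. The classical Artin--Rees lemma, applied to the syzygies of $B$ over $B[x]$, gives $c_0$ such that $\pi_jB_{r+c_0}\to\pi_jB_r$ is zero for all $r$ and all $j>0$.

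The map $\tau_{\le j}B_r\to\tau_{\le j-1}B_r$ is functorially a base change of the zero section
\[\tau_{\le j-1}B_r\To\tau_{\le j-1}B_r\oplus(\pi_jB_r)[j+1]\]
by \cite[\S7.4.1]{HA}, and this zero section is a $c_0$-isomorphism. By Lemma \ref{lem:towers}, $B_r\to B/\cI^rB$ is a $dc_0$-isomorphism of $B$-algebras. The same argument for $R$, followed by base change, treats $B_r\to B\otimes_RR/\cI^r$. Lemma \ref{lem:towers}(i) completes the proof.
\end{proof}

\section{Excision for free quotients}\label{sec:exc}

\subsection{Killing an endofunctor}
Let $\cQ$ be dualisable, $G$ an endofunctor of $\cQ$, and $\varepsilon:G\to\id$ a natural transformation. Write $\cQ\quo G$ for the category of objects $x\in\cQ$ equipped with a null-homotopy of $\varepsilon_x$. The forgetful functor $u:\cQ\quo G\to\cQ$ is conservative and preserves limits and colimits. Let $\ell$ be its left adjoint. The monad $u\ell$ is the free algebra on the pointed endofunctor $\cone(\varepsilon)$, i.e., its James construction. So $\cQ\quo G$ is dualisable, and the following standard properties hold.
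\begin{itemize}
\item[(Q1)] The functor $u\ell$ has an exhaustive increasing filtration whose graded pieces are the iterates $(G[1])^j$, $j\ge0$.
\item[(Q2)] There is a cofibre sequence $\ell G[1]u\to\ell u\to\id$. It corresponds to the formula $\Hom(y,y')=\fib\big(\Hom(uy,uy')\to\Hom(Guy[1],uy')\big)$.
\item[(Q3)] The map $Gu\to u$ is null. Hence $u$ is a retract of $\cone(\varepsilon)u$.
\end{itemize}
If $\cQ$, $G$ and $\varepsilon$ are $\cT$-linear, then so is all of this, and $(\cQ\quo G)_P=\cQ_P\quo G$ for every commutative algebra $P$ in $\cT$. In that case (Q2) and (Q3) show that $\cQ\quo G$ has finite exponent if $\cone(\varepsilon)$ does.

\subsection{Exchanging two functors}
The next proposition is a variant of the descriptions of the $K$-theory of pushouts due to Waldhausen \cite{Wa} and Land--Tamme \cite{LT23}. We prove the form that we need. The functors $\alpha$ and $\beta$ are not assumed to be adjoint or strongly continuous.

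\begin{proposition}\label{prop:exchange}
Let $\alpha:\cS\to\cQ$ and $\beta:\cQ\to\cS$ be functors between dualisable categories, and let $\varepsilon:\alpha\beta\to\id$. There is a monad on $\cS$ with underlying functor $\id\oplus\beta\alpha$, with module category $\cS'$, and a strongly continuous retraction $\cS'\to\cS$ of the free functor, such that
\[\fib\big(E(\cQ)\to E(\cQ\quo\alpha\beta)\big)\simeq\fib\big(E(\cS')\to E(\cS)\big)\]
for every localising invariant $E$.
\end{proposition}
\begin{proof}
Let $\cL$ be the category of quadruples $y=(x,t,i,h)$, where $x\in\cQ$, $t\in\cS$, $i:t\to\beta x$, and $h$ is a null-homotopy of $\varepsilon_x\alpha(i):\alpha t\to x$. Its mapping spectra are
\[\Hom(y,y')=\fib\Big(\Hom\big((x,t,i),(x',t',i')\big)\To\Hom(\alpha t[1],x')\Big).\]
The functors $e(y):=x$ and $e'(y):=\cone(i)$ preserve colimits and are jointly conservative. They have left adjoints
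\[\lambda(x)=(x,0,0,0),\qquad\lambda'(s)=(\alpha s,s[-1],0,h_s),\]
where $h_s$ is the null-homotopy of $0:\alpha s[-1]\to\alpha s$ given by $\id_{\alpha s}$. This is clear for $\lambda$. For $y=\lambda'(s)$, the first term of the formula is $\Hom(\alpha s,x')\oplus\Hom(s,\cone(i'))$, and its first summand maps by an equivalence to the second term. So $\Hom(\lambda's,y')=\Hom(s,e'y')$. In particular $\cL$ is monadic over $\cQ\times\cS$, hence dualisable.

We have $e\lambda=\id$ and $e'\lambda'=\id\oplus\beta\alpha$. By Barr--Beck, the localising subcategory $\cS'\subseteq\cL$ generated by the image of $\lambda'$ is the category of modules over the monad $e'\lambda'$. Moreover $e'$ identifies $\ker e$ with $\cS$, and $e$ identifies $\ker e'$ with $\cQ\quo\alpha\beta$. The left adjoints to the inclusions of these kernels give two short exact sequences of dualisable categories,
\begin{equation}\label{eq:two}
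\cQ\xrightarrow{\ \lambda\ }\cL\To\cS,\qquad\cS'\To\cL\To\cQ\quo\alpha\beta.
\end{equation}
Passing to right adjoints shows that $\cS\to\cS'\to\cL\to\cS$ is the identity and that $\cQ\to\cL\to\cQ\quo\alpha\beta$ is $\ell$. Both fibres in the statement are therefore the fibre of $E(\cQ)\oplus E(\cS')\to E(\cL)$.
\end{proof}

We recall Waldhausen's connectivity estimate (see \cite[Lem.~2.4]{LT19}): if a map of connective $\bE_1$-rings has $m$-connective fibre, with $m\ge1$, then the induced map on $K$-theory has $(m+1)$-connective fibre.

\begin{corollary}\label{cor:conn}
Suppose in addition that $\cS=D(S)$ for a connective ring spectrum $S$, and that $\beta\alpha(S)$ is $m$-connective, with $m\ge1$. Then the fibre of $K(\cQ)\to K(\cQ\quo\alpha\beta)$ is $m$-connective.
\end{corollary}
\begin{proof}
The category $\cS'$ is compactly generated by $\lambda'(S)$, whose endomorphism ring has underlying spectrum $S\oplus\beta\alpha(S)$. The retraction is base change along a ring map to $S$ with fibre $\beta\alpha(S)$.
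\end{proof}

\begin{corollary}[Excision]\label{cor:exc}
Let $\Phi:\cC\to\cD$ be a strongly continuous functor between dualisable categories, and let $\beta:\cD\to\cC$ be a functor. Suppose given $\varepsilon:\Phi\beta\to\id$, $\delta:\beta\Phi\to\id$, and a homotopy $\Phi\delta\simeq\varepsilon\Phi$. Then $(x,h)\mapsto(\Phi x,\Phi h)$ defines the bottom arrow in a commutative square of strongly continuous functors
\[\xymatrix{\cC\ar[r]^\Phi\ar[d]_\ell&\cD\ar[d]^\ell\\ \cC\quo\beta\Phi\ar[r]&\cD\quo\Phi\beta,}\]
and every localising invariant takes this square to a cartesian square. If the data are $\cT$-linear then so is the square, and the conclusion also holds after applying $(-)_P$.
\end{corollary}
\begin{proof}
Apply the preceding construction twice with $\cS=\cC$. The triple $(\id,\beta\Phi,\delta)$ gives a category $\cL_\cC$, and $(\Phi,\beta,\varepsilon)$ gives $\cL_\cD$. Define
\[\Psi:\cL_\cC\To\cL_\cD,\qquad(x,t,i,h)\mapsto(\Phi x,t,i,\Phi h).\]
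The formulae above give $e\Psi=\Phi e$, $e'\Psi=e'$, $\Psi\lambda=\lambda\Phi$ and $\Psi\lambda'=\lambda'$. Since the images of $\lambda$ and $\lambda'$ generate, $\Psi$ is strongly continuous. It respects both sequences \eqref{eq:two}, and induces equivalences on $\cS$ and on $\cS'$.

The first sequence identifies the cone of $E(\Psi)$ with that of $E(\Phi)$. The second identifies it with the cone of $E(\cC\quo\beta\Phi)\to E(\cD\quo\Phi\beta)$. This proves the first claim. For the second, apply the first to the induced data on $\cC_P$ and $\cD_P$.
\end{proof}

\section{Pro cdh-descent for $K$-theory}\label{sec:desc}

\subsection{Geometric preliminaries}
Until the end of Section \ref{ssec:main} we work in one of two situations.
\begin{itemize}
\item[(A)] We are given an abstract blow-up square of moderate stacks.
\item[(B)] $f:X'\to X$ is a proper morphism of finite type between Noetherian spectral schemes with truncated structure sheaves, and $X$ is affine. The morphism $f$ is an isomorphism outside the classical closed subscheme $Y$ defined by an ideal $\cI\subseteq\pi_0\cO_X$.
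\end{itemize}
Put $\cT=D(X)$. Exponents now refer to the algebra $\cO_Y$, so that $N=\fib(\cO_X\to\cO_Y)$ is connective. On a stack over $X$, a quasi-coherent sheaf killed by $\cI^a$ has exponent $\le a$. Conversely, the homotopy sheaves of an object of exponent $\le a$ are killed by $\cI^a$. In particular, bounded coherent complexes vanishing over $U$ have finite exponent.

In the representable case, the ideal in the next lemma plays the role of the non-rational loci of Kuznetsov and Lunts \cite{KL}.

\begin{lemma}\label{lem:L}
There are a connective $L\in D(X')$ with $f_*L$ connective, a map $L\to\cO_{X'}$, and a lift $\delta:f_*L\to\cO_X$ of $f_*L\to f_*\cO_{X'}$, such that the cones of $L\to\cO_{X'}$ and $\delta$ have finite exponent.

If $f$ is representable in case (A), there is an ideal $\fc$ with the same radical as $\cI$ such that, for all $s\gg0$, we may take $L=\fc^s\cO_{X'}$ and $f_*L=\fc^s$.
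\end{lemma}
\begin{proof}
Suppose first that we are in case (A) and $f$ is representable. By \cite[Thms.~A \& 3.1]{Ry}, there is a sequence of blow-ups of $X$ with centres over $Y$ after which the strict transform of $f$ is an isomorphism. Blow up the inverse image of $Y$ as well. The composite is the blow-up $\widetilde X$ of a single ideal $\fc$ with the same radical as $\cI$, and $q:\widetilde X\to X'$ is the blow-up of $\fc\cO_{X'}$. The ideal $\cO(1)=\fc\cO_{\widetilde X}$ is ample over both $X$ and $X'$.

Let $M$ be a coherent sheaf on $X'$, and $\widetilde M$ the sheaf on $\widetilde X$ attached to $\bigoplus_s\fc^sM$. By Serre's theorems, for $s\gg0$ we have $q_*\widetilde M(s)=\fc^sM$, the complex $(fq)_*\widetilde M(s)$ is discrete, and $(fq)_*\cO(s)=\fc^s$. Therefore
\begin{equation}\label{eq:serre}
f_*(\fc^sM)\text{ is discrete}\quad\text{and}\quad f_*(\fc^s\cO_{X'})=\fc^s\qquad(s\gg0).
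\end{equation}

For general $f$ in case (A), the diagonal of $f$ is proper with affine fibres, hence finite. Let $X'\xrightarrow{g}X''\to X$ be the relative coarse moduli space \cite[\S3]{AOV}. The relative stabilisers are linearly reductive, so $g_*\cO_{X'}=\cO_{X''}$ in the derived sense. The morphism $X''\to X$ is representable, proper, and an isomorphism over $U$. By the projection formula we may take $L=g^*(\fc^s\cO_{X''})$.

In case (B), choose $\fc$ for the underlying classical schemes. We construct by induction maps $L_j\to\tau_{\le j}\cO_{X'}$, with $L_j$ and $f_*L_j$ connective and with cone of finite exponent. Start from $L_{-1}=0$. Replacing $L_j$ by $N^{\otimes a}\otimes L_j$ preserves these conditions, and makes null any given map from $L_j$ to an object of exponent $\le a$.

Put $M=\pi_{j+1}\cO_{X'}$ and choose $s$ as in \eqref{eq:serre}. Since $M/\fc^sM$ has finite exponent, after such a replacement the composite $L_j\to\tau_{\le j}\cO_{X'}\to M[j+2]$ with the $k$-invariant lifts to $\fc^sM[j+2]$. Let $L_{j+1}$ be the fibre of this lift. After finitely many steps we obtain $L\to\cO_{X'}$.

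Finally, $\cone(\cO_X\to f_*\cO_{X'})$ is bounded coherent and vanishes over $U$. One more replacement therefore produces $\delta$. Its cone has finite exponent by the octahedral axiom.
\end{proof}

Let $W$ be the derived fibre product $X'\times_XX'$, with diagonal $\Delta$. An object $F\in D(W)$ defines a $\cT$-linear endofunctor $\Theta(F):=\pr_{1*}(F\otimes\pr_2^*-)$ of $D(X')$, and $\Theta$ is itself $\cT$-linear. Put
\[\beta:=f_*(L\otimes-),\qquad H:=\cone(\pr_2^*L\to\Delta_*\cO_{X'}),\]
and let $\varepsilon$ be the composite $f^*\beta\to L\otimes-\to\id$. By base change, $\Theta(H)=\cone(\varepsilon)$. Since $\Delta$ is affine, $H$ is connective.

\begin{lemma}\label{lem:H}
For each $m\ge1$ the object $\tau_{<m}H$ has finite exponent. In case (A) there is an integer $a$ such that $\cI^a$ kills all homotopy sheaves of $H$ and of $\cone(\cO_W\to\Delta_*\cO_{X'})$. Hence $\tau_{<m}H$ has exponent $\le am$.
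\end{lemma}
\begin{proof}
The cone of $\pr_2^*L\to\cO_W$ has finite exponent. So it is enough to consider the homotopy sheaves of $\cone(\cO_W\to\Delta_*\cO_{X'})$. Each is coherent and vanishes over $U$, which proves the first claim.

In case (A) it remains to find one power of $\cI$ killing $\pi_j\cO_W$ for all large $j$. Choose smooth covers $\Spec R\to X$ and $\Spec B\to X'\times_X\Spec R$. Locally $\pi_j\cO_W$ is $\Tor_j^R(B,B)$. Write $B$ as a quotient of a polynomial algebra $\Lambda$ over $R$, and let $t$ be one of finitely many generators of $\cI R$.

Since $B[1/t]$ is smooth over $R[1/t]$, it has finite projective dimension over $\Lambda[1/t]$. So for some $d$, a $d$-th syzygy $Z$ of $B$ over $\Lambda$ becomes projective on inverting $t$. Then multiplication by some power $t^b$ on $Z$ factors through a free $\Lambda$-module. As $\Lambda$ is flat over $R$, the element $t^b$ kills $\Tor_j^R(B,B)=\Tor^R_{j-d}(Z,B)$ for all $j>d$.
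\end{proof}

\subsection{The main theorem}\label{ssec:main}
For a commutative algebra $P$ in $\cT$, put
\[K(f;P):=\fib\big(K(D(X)_P)\to K(D(X')_P)\big).\]

\begin{proposition}\label{prop:structure}
There is an integer $c$ with the following property. For every $m\ge c$ there are a $\cT$-linear, strongly continuous functor $\cN\to\cN'$ between dualisable categories of finite exponent, and a map
\[K(f;P)\To\fib\big(K(\cN_P)\to K(\cN'_P)\big),\]
natural in $P$, whose fibre is $(m-c)$-connective for every connective $P$. In case (A) both exponents are at most $cm$.
\end{proposition}
\begin{proof}
\emph{Step 1: excision.} By the projection formula, $\beta f^*=f_*L\otimes-$. The transformations $f^*\delta$ and $\varepsilon f^*$ are $\cT$-linear, so they are determined by their values on $\cO_X$. These values agree, since both are adjoint to $f_*L\to f_*\cO_{X'}$. Put
\[\cN:=D(X)\quo\beta f^*,\qquad\cQ^0:=D(X')\quo f^*\beta.\]
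Corollary \ref{cor:exc} gives $K(f;P)\simeq\fib(K(\cN_P)\to K(\cQ^0_P))$. The category $\cN$ has finite exponent because $\cone(\delta)$ does. We shall obtain $\cN'$ from $\cQ^0$ by killing the contribution of $\tau_{\ge m}H$.

\emph{Step 2: construction of $\cN'$.} Choose a smooth affine cover $\pi:V\to X'$ in case (A), and the disjoint union of a finite affine open cover in case (B). The algebra $A':=\pi_*\cO_V$ is descendable. In case (B) this is because the tensor product, over the opens $V_i$ of the cover, of the fibres of the maps from $\cO_{X'}$ to the pushforward of $\cO_{V_i}$ is zero. Form $N'$ and $A'_j$ from $A'$ as in Section \ref{ssec:exp}, and fix a retraction $A'_k\to\cO_{X'}$ of the unit.

Put $G:=\Theta(\tau_{\ge m}H)$ and, for $0\le j<k$,
\[\gamma_j:=\pi^*\big(N'^{\otimes(k-j-1)}\otimes G(-)\big).\]
Then $\pi_*\gamma_j$ is the fibre of $A'_{k-j}\otimes G\to A'_{k-j-1}\otimes G$.

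We define $\cT$-linear categories $\cQ^0,\dots,\cQ^k$, each monadic over $D(X')$ with adjunction $\ell_j\dashv u_j$, together with maps $\theta_j:(A'_{k-j}\otimes G)u_j\to u_j$. By (Q3) there is a retraction $\mu:\Theta(H)u_0\to u_0$. Let $\theta_0$ be the composite
\[(A'_k\otimes G)u_0\To Gu_0\To\Theta(H)u_0\xrightarrow{\ \mu\ }u_0.\]
Given $\theta_j$, restrict it to a map $\pi_*\gamma_ju_j\to u_j$, take the adjoint $\ell_j\pi_*\gamma_ju_j\to\id$, and set
\[\cQ^{j+1}:=\cQ^j\quo(\ell_j\pi_*\gamma_ju_j).\]
By (Q3) the map $\pi_*\gamma_ju_{j+1}\to u_{j+1}$ is null. So on $\cQ^{j+1}$ the map $\theta_j$ factors through a map $\theta_{j+1}$ as required. Put $\cN':=\cQ^k$.

\emph{Step 3: the exponent of $\cN'$.} Since $A'_0=0$, the map $\theta_0$ becomes null on $\cQ^k$. Hence so does $Gu_k\to u_k$. Thus $\mu$ factors through $\Theta(\tau_{<m}H)u_k$, and $u_k$ is a retract of this functor. By Lemma \ref{lem:H}, $u_k$ has finite exponent, which is at most $am$ in case (A).

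Now apply (Q2) to each of the $k+1$ free quotients in turn, precomposing with the forgetful functor from $\cQ^k$. It shows that the exponents of the successive forgetful functors $\cQ^k\to\cQ^0$, \dots, $\cQ^k\to\cQ^k$ at most double at each step. So $\cN'$ has finite exponent, which is at most $2^{k+1}am$ in case (A).

\emph{Step 4: connectivity.} Say that a functor has \emph{level $\ge b$} if it takes connective objects to $b$-connective objects. Choose $e\ge0$ such that $f_*$, $\pr_{1*}$ and $\pi_*$ have level $\ge-e$. Then $\gamma_j$ has level $\ge m-e-k(e+1)$. Put $c_1:=3e+k(e+1)$ and assume that $m>c_1$.

We claim that each $u_j\ell_j$ has level $\ge-e$. By (Q1), the graded pieces of $u_0\ell_0$ are the identity and the functors
\[f^*\big((f_*L)^{\otimes(i-1)}\otimes\beta(-)\big)[i]\qquad(i\ge1).\]
These have level $\ge-e$ because $L$ and $f_*L$ are connective. The graded pieces of $u_{j+1}\ell_{j+1}$ are $u_j\ell_j(\pi_*\gamma_ju_j\ell_j[1])^i$ for $i\ge0$. By induction the functor in parentheses has level $\ge0$, and the claim follows.

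The endofunctor killed in passing from $\cQ^j$ to $\cQ^{j+1}$ factors as
\[\cQ^j\xrightarrow{\ \gamma_ju_j\ }D(V)\xrightarrow{\ \ell_j\pi_*\ }\cQ^j.\]
The composite in the other order, $\gamma_ju_j\ell_j\pi_*$, has level $\ge m-c_1$. If $P$ is connective, then $D(V)_P$ is the module category of a connective ring spectrum. So Corollary \ref{cor:conn} shows that $K(\cQ^j_P)\to K(\cQ^{j+1}_P)$ has $(m-c_1)$-connective fibre. The same then holds for $K(\cQ^0_P)\to K(\cN'_P)$. Since $a$, $k$ and $c_1$ do not depend on $m$ or $P$, this proves the proposition.
\end{proof}

\begin{theorem}[Artin--Rees theorem for $K$-theory]\label{thm:main}
For an abstract blow-up square of moderate stacks there is an integer $c$ such that $K_n(X,X',sY)\to K_n(X,X',rY)$ is zero for all $n\in\bZ$, $r\ge1$ and $s\ge r+c\max(n,1)$.
\end{theorem}
\begin{proof}
Put $P_r:=\cO_X/\cI^r$ and $F_r:=\fib(K(f;\cO_X)\to K(f;P_r))$. We have $D(X)_{P_r}=D(rY)$. By Proposition \ref{prop:AR}, $K(D(X')_{P_r})\to K(rY')$ is a $c_0$-isomorphism for some $c_0$. So the cone of $F_r\to K(X,X',rY)$ has null transition maps of length $c_0$, and it suffices to prove the assertion for $\pi_nF_r$.

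Let $c'$ be the constant of Proposition \ref{prop:structure}, and apply that proposition with $m=\max(n,1)+c'+2$. Then $\pi_nF_r$ injects, compatibly in $r$, into $\pi_n$ of the fibre of
\[\fib\big(K(\cN)\to K(\cN_{P_r})\big)\To\fib\big(K(\cN')\to K(\cN'_{P_r})\big).\]
By Proposition \ref{prop:AR}, $\cO_Y\to\cO_Y\otimes P_r$ is a $c''$-isomorphism for some $c''$. By Corollary \ref{cor:nil}, both displayed towers have null transition maps of length $2c'c''m$. Hence $\pi_nF_{r+4c'c''m}\to\pi_nF_r$ is zero. Finally, $m\le(c'+3)\max(n,1)$.
\end{proof}

The relative $K$-groups of $f$ can therefore be read off from two explicit thickenings.

\begin{corollary}
If $r$ and $s-r$ exceed $c\max(n,1)$, then $K_n(X,X')$ maps isomorphically onto the image of $K_n(sY,sY')\to K_n(rY,rY')$.
\end{corollary}
\begin{proof}
Consider the exact sequence
\[K_n(X,X',rY)\to K_n(X,X')\to K_n(rY,rY')\to K_{n-1}(X,X',rY).\]
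The first map factors through the transition map to level $1$, so it is zero. The last map kills everything coming from level $s$.
\end{proof}

\subsection{Smooth complements}

\begin{theorem}[Uniform descent]\label{thm:smooth}
Consider an abstract blow-up square of schemes of finite type over a field $k$, with $U$ smooth over $k$. For every localising invariant $E$ and every $r$ there is $s\ge r$ such that $E(X,X',sY)\to E(X,X',rY)$ is null.
\end{theorem}
\begin{proof}
By Zariski descent we may assume that $X$ is affine. Let $C$ be the pushforward of $\cone(\cO_W\to\Delta_*\cO_{X'})$ to $X'\times_kX'$. The two actions of $\cO_X$ on $C$ agree. We first show that $C$ has finite exponent for the action of $\cT$ through the second factor.

By Mayer--Vietoris we may restrict to a product $\Spec B$ of affine opens of $X'$. It suffices to show that each $t\in\cI$ acts nilpotently on $C\in D(B)$. Indeed, $C$ is then a retract of its tensor product with the Koszul complex on powers of generators of $\cI$, and that complex has finite exponent.

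Put $g=t\otimes t\in B$. Resolve $B$ by finite free $B\otimes_kB$-modules, and let $Q\to B$ be the subcomplex formed by the first $d$ terms. Since $B[1/g]$ is smooth, for large $d$ the map $B\to\cone(Q\to B)$ vanishes on inverting $g\otimes g$. So multiplication by some power $g^b$ on the bimodule $B$ factors through $Q$. Hence $g^b:C\to C$ factors through $Q\otimes_BC$, naturally in $C$.

By Lemma \ref{lem:H}, some $g^a$ kills the homology of $C$, and so is null as a $k$-linear map. It therefore induces the null map on $B\otimes_kC$, and $g^{ad}$ induces the null map on $Q\otimes_BC$. Thus $g^{b+ad}$ is null on $C$, as claimed.

Now take $\fc$ as in Lemma \ref{lem:L}. For $j\gg0$ put $\fb_j:=\fc^j\cO_{X'}$ and $G_j:=f^*f_*(\fb_j\otimes-)$, and define towers of $\cT$-linear categories
\[\cC^j:=D(X)\quo(\fc^j\otimes-),\qquad\cD^j:=D(X')\quo G_j,\qquad\bar\cD^j:=D(X')\quo(\fb_j\otimes-).\]
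Let $P_r=\cO_X/\cI^r$, and define $E(f;P)$ as for $K$-theory. By Corollary \ref{cor:exc}, $E(f;P)$ is the fibre of $E(\cC^j_P)\to E(\cD^j_P)$, compatibly in $j$ and $P$. By Proposition \ref{prop:AR} it is enough to prove that $E(f;\cO_X)\to\{E(f;P_r)\}_r$ is a pro isomorphism. This will follow if
\begin{equation}\label{eq:double}
\{E(\cQ^j)\}_j\To\{E(\cQ^j_{P_r})\}_{j,r}
\end{equation}
is a pro isomorphism for $\cQ^j=\cC^j$ and for $\cQ^j=\cD^j$. By Corollary \ref{cor:nil}, it is one for $\cC^j$ and for $\bar\cD^j$, since these categories have finite exponent.

It remains to compare $\cD^j$ with $\bar\cD^j$. Proposition \ref{prop:AR} gives $\{\fb_j\}\simeq\{f^*\fc^j\}$ and $\{\fc^j\otimes\cO_Y\}\simeq0$. Hence $\{\fb_j\otimes M\}_j$ is pro zero whenever $M$ has finite exponent. The cone of $G_j\to\fb_j\otimes-$ has kernel $C\otimes\pr_2^*\fb_j$ on $X'\times_kX'$, so it is pro zero as a tower of functors. Taking James constructions shows that $\{\cD^j\}\to\{\bar\cD^j\}$ is a pro isomorphism.

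For fixed $r$, the tower $\{\fb_j\otimes P_r\}_j$ is pro zero, also as a tower of $P_r$-modules. So both $\{\cD^j_{P_r}\}_j$ and $\{\bar\cD^j_{P_r}\}_j$ are pro isomorphic to $D(X')_{P_r}$. This proves that \eqref{eq:double} is a pro isomorphism for $\cD^j$.
\end{proof}

\subsection{Spectral schemes}
Let $X$ be a quasi-compact, quasi-separated spectral scheme, and $Y\subseteq|X|$ a closed subset with quasi-compact complement. The formal completion along $Y$ is the subfunctor of $X$ consisting of the maps which land set-theoretically in $Y$. Write it as a filtered colimit of spectral schemes $Y_\lambda$ affine over $X$. For example, one can use the spectra of all compact connective $\cO_X$-algebras vanishing outside $Y$. If $X$ is affine, one can use a tower of algebras \cite[Lem.~8.1.2.2]{SAG}.

\begin{theorem}[Pro cdh-descent for spectral schemes]\label{thm:spectral}
Let $f:X'\to X$ be proper, locally almost of finite presentation, and an isomorphism outside $Y$. Then
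\[\{K_n(X,Y_\lambda)\}_\lambda\To\{K_n(X',X'\times_XY_\lambda)\}_\lambda\]
is an isomorphism of pro abelian groups for all $n\in\bZ$.
\end{theorem}
\begin{proof}
By Zariski descent we may assume that $X=\Spec R$. Fix $n$. We must show that $\pi_n$ of the birelative pro spectrum vanishes. By Waldhausen's estimate and Zariski descent, this pro group is unchanged if we modify $X$ and $X'$ by maps inducing equivalences on $m$-truncations, and base change the $Y_\lambda$ accordingly. Here $m$ is large in terms of $n$ and the underlying classical schemes.

Write $R$ as a filtered colimit of finitely presented connective $\bE_\infty$-rings, which are Noetherian \cite[Prop.~7.2.4.31]{HA}. By Noetherian approximation \cite[Thm.~4.4.2.2]{SAG}, $\tau_{\le m}X'$ is the $m$-truncation of the base change of an $m$-truncated Noetherian spectral scheme $X'_0$ of finite type over one of these rings $R_0$. After enlarging $R_0$, the set $Y$ comes from a classical closed subscheme $Y_0$, and $X'_0\to\Spec\tau_{\le m}R_0$ is proper and an isomorphism outside $Y_0$. Replacing $R_0$ and $R$ by their $m$-truncations, we may thus assume that $f$ is the base change of a morphism $f_0:X'_0\to\Spec R_0$ as in case (B).

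Let $\{P_r\}_r$ be a tower of connective $R_0$-algebras presenting the completion along $Y_0$. Then $\{R\otimes_{R_0}P_r\}_r$ presents the completion along $Y$. The map $\cO_{Y_0}\to\{\cO_{Y_0}\otimes_{R_0}P_r\}_r$ is a pro isomorphism of algebras, because both sides corepresent the same functor on connective $R_0$-algebras.

Apply Proposition \ref{prop:structure} to $f_0$, with a parameter large compared to $n$, and to the algebras $P=R$ and $P=R\otimes_{R_0}P_r$. The categories $\cN_R$ and $\cN'_R$ have finite exponent. By Corollary \ref{cor:nil}, $\pi_n$ of the fibre of $K(f_0;R)\to\{K(f_0;R\otimes_{R_0}P_r)\}_r$ is pro zero, as required.
\end{proof}

\begin{remark}
The only special property of $K$-theory used in Theorems \ref{thm:main} and \ref{thm:spectral} is Waldhausen's estimate. Both therefore hold for every localising invariant which is $k$-connective for some $k$ in the sense of \cite{LT19}, such as topological Hochschild and cyclic homology.
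\end{remark}

\section{Sharpness of Theorem \ref{thm:main}}\label{sec:sharp}
Both examples rest on the following observation. Suppose that $z\in K_{n+1}(X')$ vanishes in $K_{n+1}(sY')$ but does not come from $K_{n+1}(X)$. Its boundary in $K_n(X,X')$ is then non-zero and vanishes in $K_n(sY,sY')$, so it lifts to $K_n(X,X',sY)$. This lift has non-zero image in $K_n(X,X',rY)$ for every $r\le s$.

\subsection{Linear growth is necessary}
\begin{proof}[Proof of Theorem \ref{B}(i)]
Put $R=\bQ[t,x]/(tx^2)$ and $B=\bQ[t,x]/(x^2)$. We grade these rings, and their Hochschild and cyclic homology over $\bQ$, by the \emph{weight} in $t$.

Goodwillie's theorem \cite{Go} gives a natural isomorphism $K_{n+1}(B,(x))\cong\HC_n(B,(x))$. Under it the Dennis trace becomes Connes' operator $\HC_n(B,(x))\to\HH_{n+1}(B,(x))$. This operator is injective in positive weight, and the relative groups are direct summands of the absolute ones. The weight one part of $\HC_n(B,(x))$ is the reduced group $\widetilde{\HH}_n(\bQ[x]/(x^2))\cong\bQ$. So there is a class $z_1\in K_{n+1}(B)$ which vanishes at $t=0$ and whose trace is non-zero of weight one.

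Let $z_s$ be the image of $z_1$ under $t\mapsto t^s$. It vanishes in $K_{n+1}(B/t^s)$. The substitution is injective on $\HH_*(B)=\HH_*(\bQ[x]/(x^2))\otimes\Omega^*_{\bQ[t]}$, so the trace of $z_s$ is non-zero of weight $s$.

On the other hand $R$ is a hypersurface, so $\HH_*(R)$ is the homology of a complex
\[R\otimes\Lambda(dt,dx)\otimes\bQ[\sigma].\]
Here $\sigma$ corresponds to the relation $tx^2$, and has degree $2$ and weight $1$. A monomial $\sigma^j(dt)^a(dx)^b$ of degree $2j+a+b=n+1$ has weight $j+a\ge n/2$, since $b\le1$. Thus $\HH_{n+1}(R)$ is concentrated in weights $\ge n/2$. If $s<n/2$, it follows that $z_s$ does not come from $K_{n+1}(R)$.
\end{proof}

\begin{remark}\label{rem:BKRS}
In this example $\{K(X,X',rY)\}_r$ is a non-zero pro spectrum, although all its pro homotopy groups vanish. Applying the same argument to the traces of the $z_s$ shows that the localising invariant $E=\bigoplus_{j\in\bZ}\HH[j]$ has $\{\pi_0E(X,X',rY)\}_r\ne0$. So the word ``cartesian'' in \cite[Thm.~C]{BKRS} has to be understood in the weak sense of \cite{KST,KeST}. The extension to arbitrary localising invariants, mentioned after that theorem, needs a hypothesis on the invariant or on the square.
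\end{remark}

\subsection{Wild stabilisers}
\begin{proof}[Proof of Theorem \ref{B}(ii)]
In this proof $K$ denotes the $K$-theory of perfect complexes. Put $O=\bF_p[t]_{(t)}$ and $A=O[\epsilon]/(\epsilon^2,t\epsilon)$. Consider the finite flat commutative group scheme of order $p^2$ over $A$
\[\Gamma:=\{(y,i):y^p=i\epsilon\}\subseteq\mathbb G_a\times\bZ/p.\]
Let $G$ be its Cartier dual and put $X:=BG$. The regular representation presents $X$ as the quotient of the affine scheme $GL_{p^2,A}/G$ by $GL_{p^2}$. The closed substacks $X'=V(\epsilon)$ and $Y=V(t)$ define an abstract blow-up square.

Let $A'$ be an $A$-algebra. By Cartier duality, perfect complexes on $BG_{A'}$ are the complexes of $\cO(\Gamma_{A'})$-modules which are perfect over $A'$. The component $i=1$ of $\Gamma$ is the spectrum of the local ring $R:=A[y]/(y^p-\epsilon)$. It gives a natural direct factor $\cP(A')$, consisting of the complexes of $R\otimes_AA'$-modules which are perfect over $A'$.

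We claim that $\cP(A)$ is the category of perfect complexes over $R$. Let $M\in\cP(A)$. Then $\bar M:=M\otimes_AA/t$ is a complex over $R/t=\bF_p[y]/(y^{2p})$ which is perfect over the subring $A/t=\bF_p[y^p]/(y^{2p})$. Modulo perfect complexes over $R/t$, it is a shift of a finite module. This module is perfect, hence free, over $A/t$. But $\bF_p[y]/(y^j)$, for $1\le j\le2p$, is free over $A/t$ only when $j=2p$. So $\bar M$ is perfect over $R/t$. Therefore $M\otimes_R\bF_p$ is bounded, and $M$ is perfect over $R$, proving the claim.

In particular $K_1(\cP(A))=R^\times$. Forgetting the action of $y$ gives a homomorphism
\[\nu:K_1(\cP(O))\To K_1(O)=O^\times.\]
On the image of $K_1(\cP(A))$ it is the norm from $O[y]/(y^p)$ to $O$, whose values are $p$-th powers.

Regard $O$ as an object of $\cP(O)$ with $y$ acting by zero. Let $z_s\in K_1(\cP(O))$ be the class of its automorphism $1+t^s$. Then $z_s$ vanishes in $K_1(\cP(O/t^s))$. If $p\nmid s$, then $\nu(z_s)=1+t^s$ is not a $p$-th power, so $z_s$ does not come from $K_1(X)$. Hence $K_0(X,X',sY)\to K_0(X,X',Y)$ is non-zero for all $s$ prime to $p$.
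\end{proof}

\end{document}
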